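\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\dd}{\mathsf d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Dispersive shock formation in two and three dimensions]{A transversality approach to dispersive shock formation in two and three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

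\begin{abstract}
We study the semiclassical defocusing nonlinear Schr\"odinger equation in two and three dimensions, without symmetry, at the time when the limiting Euler flow forms a nondegenerate pre-shock. We prove that density and velocity converge uniformly up to the singular time at the sharp rate $\eps^{2/7}$. Near the pre-shock, and slightly beyond it, they are given up to $\OO(\eps^{4/7})$ by the pole-free solution of the Painlev\'e equation $P_I^2$. Thus Dubrovin's universality holds in several space dimensions. We obtain the same formula at a nondegenerate pre-shock of the generalized Kadomtsev--Petviashvili equations, as conjectured by Dubrovin, Grava, and Klein. The equations need not be integrable. The main tool is an estimate for the linearized Euler equations which comes from the transversality of the characteristic families.
\end{abstract}

\maketitle

\section{Introduction}

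When a compressive wave steepens in a weakly dispersive medium, the gradient blowup predicted by the hyperbolic approximation does not occur. Rapid oscillations appear instead. Dubrovin~\cite{Du} conjectured that their onset is \emph{universal}: after rescaling, one special function describes it, whatever the equation and the generic data. The proofs in the literature use integrability and are confined to one space dimension (see \S\,\ref{sec:prior}).

This paper proves universality in two and three dimensions. There the wave front is curved, it breaks first at a single point, and the oscillations spread sideways from that point. We treat the defocusing nonlinear Schr\"odinger (NLS) equation and the generalized Kadomtsev--Petviashvili (KP) equations.

In place of inverse scattering we use the mechanism by which Neal, Shkoller, and Vicol~\cite{NSV} control the Euler equations at a pre-shock. Along the characteristic families that do not break, the singular space derivative is the time derivative of a bounded quantity (see \S\,\ref{sec:ideas}).

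\subsection{The equations}

Let $n\in\{2,3\}$ and $x=(x_1,y)\in\R\times\R^{n-1}$. The semiclassical NLS equation is
\begin{equation}\label{nls}
i\eps\p_t\psi+\tfrac{\eps^2}2\Delta\psi=g(|\psi|^2)\psi,\qquad \psi|_{t=t_0}=\sqrt{\rho_{\rm in}}\,e^{i\Phi_{\rm in}/\eps}.
\end{equation}
Here $g$ is smooth, with $g'>0$ and $3g'+\rho g''>0$ for $\rho>0$. The case $g(\rho)=\rho$ is the Gross--Pitaevskii equation. As $\eps\to0$, the density and phase formally solve the irrotational Euler equations
\begin{equation}\label{euler}
\p_t\rho+\operatorname{div}(\rho\nabla\Phi)=0,\qquad \p_t\Phi+\tfrac12|\nabla\Phi|^2+g(\rho)=0 .
\end{equation}
For $n=2$ and smooth $f$, the generalized KP equations are
\begin{equation}\label{kp}
\p_tu+\p_1f(u)+\eps^2\p_1^3u=\KK u,\qquad \KK=\varsigma\,\p_1^{-1}\p_y^2,\quad\varsigma=\pm1 .
\end{equation}
The universal profile is the real, pole-free solution $U(X,T)$ of the $P_I^2$ equation
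\begin{equation}\label{P12}
X=TU-\Big(\tfrac16U^3+\tfrac1{24}(U_X^2+2UU_{XX})+\tfrac1{240}U_{XXXX}\Big)
\end{equation}
with $U=\mp(6|X|)^{1/3}\mp\frac13 6^{2/3}T|X|^{-1/3}+\OO(|X|^{-1})$ as $X\to\pm\infty$. There is exactly one such solution; see \cite{CV} and \cite[\S\,1]{CG}.

\begin{theorem}[\bf Main result, abbreviated]
Suppose that a smooth solution of \eqref{euler} without vacuum forms a nondegenerate pre-shock at $(x,t)=(0,0)$. For every $L$ and all small $\eps$, the solution of \eqref{nls} with the same data exists and has no zeros up to time $L\eps^{4/7}$. Near the pre-shock, in a suitable Galilean frame,
\[
|\psi|^2=\rho_*+\mathsf a_0\cdot y+\mathsf a_1\,\eps^{2/7}\,U\Big(\frac{x_1-P(y,t)}{\mathsf a_2\,\eps^{6/7}},\frac{t-Q(y)}{\mathsf a_3\,\eps^{4/7}}\Big)+\OO(\eps^{4/7}).
\]
The constants, the cubic polynomial $P$, and the positive quadratic form $Q$ are computed from the Euler solution. The same expansion holds for \eqref{kp} at a nondegenerate pre-shock of its dispersionless limit.
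\end{theorem}

\subsection{Motivation and prior results}\label{sec:prior}

G\'erard~\cite{Ge} and Grenier~\cite{Gr1} justified the limit from \eqref{nls} to \eqref{euler} on time intervals where the Euler flow is smooth; see also~\cite{Ca}. That flow typically forms a shock, and the process is now well understood without symmetry \cite{Al2,Ch,BSV,AS,SV,KWYY}. For the integrable cubic equation on the line, the semiclassical limit can be followed past this time~\cite{JLM}. To our knowledge, no description of \eqref{nls} at the singular time was available for $n\ge2$.

The function $U$ goes back to Gurevich and Pitaevskii~\cite{GP}, and Suleimanov~\cite{Su} connected it with \eqref{P12}. Dubrovin~\cite{Du} formulated the universality conjecture for scalar equations. Dubrovin, Grava, Klein, and Moro~\cite{DGKM} extended it to one-dimensional systems, including NLS. Claeys and Grava~\cite{CG} proved it for the Korteweg--de Vries (KdV) equation with analytic data. An analogue for the Benjamin--Ono equation is reviewed in~\cite{GGM}. The corresponding viscous problem was solved in one dimension by matched asymptotics in \cite{ChG,ACG}.

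In two dimensions, wave breaking for the dispersionless KP equation was described in \cite{MS,GKE}. Starting from that description, Dubrovin, Grava, and Klein~\cite{DGK} conjectured the $P_I^2$ asymptotics for \eqref{kp} and tested them numerically. We know of no earlier proof, even for the integrable flux $f(u)=u^2/2$.

\subsection{New ideas}\label{sec:ideas}

Near the pre-shock the Euler gradient has size $1/|t|$. The usual energy method therefore lets errors grow like $|t|^{-M}$ with $M$ large, which swamps the effect of dispersion. However, only one characteristic family is compressed. In \cite[Lemma 3.1 and \S\,5]{NSV}, transversality is used to write the singular gradient as a derivative along the other families, which is then integrated. Without symmetry one cannot integrate along characteristic curves, so we put this exchange into the energy, through a weight in the spirit of Alinhac's ghost weight~\cite{Al3}. The linearized Euler flow then grows essentially no faster than the linearized Burgers flow (Proposition~\ref{prop:trans}).

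This weight is not compatible with the dispersive term. We use it only to build approximate solutions, whose error has size $(\eps^2|t|^{-7/2})^N$ for $t\le-\eps^{4/7}$. For large $N$ this beats the crude rate $|t|^{-M}$, as in Grenier's scheme~\cite{Gr2}.

Finally, the critical region has thickness $\eps^{6/7}$ and width $\eps^{2/7}$, and it is curved. Vector fields tangent to it do not commute with $\Delta$. We count each of them as two derivatives, which removes the loss.

\section{Pre-shocks}

\subsection{The hydrodynamic variables}

If $\psi\neq0$, then $u=(\rho,v)=(|\psi|^2,\eps\operatorname{Im}(\nabla\psi/\psi))$ solves $\RR(u)=0$, where
\begin{equation}\label{R}
\RR(u)=\p_tu+\sum_lA^l(u)\p_lu-\Big(0,\frac{\eps^2}2\nabla\frac{\Delta\sqrt\rho}{\sqrt\rho}\Big),\qquad
A^l=\begin{pmatrix}v_l&\rho\,e_l^{\mathsf T}\\ g'(\rho)e_l&v_l\,{\rm Id}\end{pmatrix}.
\end{equation}
With $B={\rm diag}(g'(\rho),\rho\,{\rm Id})$, the matrices $BA^l$ are symmetric. The sound speed is $c=\sqrt{\rho g'}$, and we set $\gamma=1+\rho c'/c=(3g'+\rho g'')/(2g')>0$.

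\subsection{Notation}

We write $\delta=\eps^{2/7}$. Constants in $\lesssim$ and $\OO(\cdot)$ do not depend on $\eps$, $x$, or $t$. A subscript $*$ denotes a value at the pre-shock. The variables $\xi$ and $y$ below have \emph{weight} 1, $t$ has weight 2, and $X$ has weight 3. By $O_j$ we mean a smooth function of $(\xi,y,t)$ whose Taylor series at the origin contains only monomials of weight at least $j$.

\subsection{Assumptions on the dispersionless solution}

\begin{definition}\label{def}
A function $u^0$, defined for $t\le0$ near the origin, has a \emph{nondegenerate pre-shock} there if
\[
u^0(\eta(\xi,y,t),y,t)=u^\flat(\xi,y,t)\qquad(t\le0)
\]
for smooth functions $\eta,u^\flat$ which, with $J=\p_\xi\eta$, satisfy at the origin
\begin{gather}
J=0,\quad\nabla_{\xi,y}J=0,\quad\nabla^2_{\xi,y}J>0,\quad\p_tJ<0,\quad\p_\xi u^\flat\neq0,\label{cusp}\\
\eta=\p_t\eta=0,\quad\nabla_y\eta=0.\label{frame}
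\end{gather}
\end{definition}

Condition \eqref{cusp} is Alinhac's geometric blowup of cusp type \cite{Al1,Al2}, the stable form of a first shock singularity; see also \cite{AS,SV}. Condition \eqref{frame} only fixes the frame of reference. For KP, a change of frame may add a linear term to $f$. Let $t_0<0$. Our hypotheses for the two equations are as follows.

\begin{itemize}
\item[\bf(E)] $(\rho^0,\Phi^0)$ solves \eqref{euler} for $t_0\le t<0$ with data $(\rho_{\rm in},\Phi_{\rm in})$. The function $u^0=(\rho^0,\nabla\Phi^0)$ is continuous on $\R^n\times[t_0,0]$, smooth there except at the origin, and equal to $(\rho_\infty,0)$ for large $|x|$. Moreover $\rho^0>0$, the origin is a nondegenerate pre-shock, and $v_*=-c_*e_1$.
\item[\bf(K)] $u^0$ solves \eqref{kp} with $\eps=0$ for $t_0\le t<0$, and the origin is a nondegenerate pre-shock. For every $\chi\in C_c^\infty(\R^2\times\R)$ equal to 1 near the origin, $(1-\chi)u^0\in C^2([t_0,0];H^\infty(\R^2))$.
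\end{itemize}

The condition on $v_*$ is also a normalization. Multiplying the Euler system and $\operatorname{curl}v=0$ by $J$ and evaluating at the origin gives $A^1_*\p_\xi u^\flat=0$ and $\p_\xi v^\flat\parallel e_1$. Hence $v_{1*}=\pm c_*$, and a reflection and a boost in $y$ give $v_*=-c_*e_1$. Then $A^1_*$ has eigenvalues $0,-c_*,-2c_*$, and its kernel is spanned by $(\rho_*/c_*,e_1)$.

Solutions satisfying (E) are constructed in \S\,\ref{sec:examples}. For KP we take the pre-shock as given, as the conjecture does, and we do not construct it.

After replacing $\xi$ by a linear combination of $\xi$ and $y$, we have $J=-t+Q(y)+\frac k2\xi^2+O_3$, where $k>0$ and $Q$ is a positive definite quadratic form. We keep this label from now on. Let $P(y,t)$ be the part of weight at most 3 of the Taylor series of $\eta(0,y,t)$. By \eqref{frame}, its part of weight at most 2 is a quadratic form $q(y)$. Set
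\begin{equation}\label{XT}
X=x_1-P(y,t),\qquad T=t-Q(y).
\end{equation}
The relation $x_1=\eta$ becomes
\begin{equation}\label{normal}
X=-T\xi+\tfrac k6\xi^3+O_4 .
\end{equation}

\subsection{Statement of the main theorems}

For $\beta\ne0$, let $a$ be the real seventh root of $12\beta/k^2$, and define
\begin{equation}\label{m}
m^\eps=a\,\eps^{2/7}\,U\Big(\frac{X}{ka^3\eps^{6/7}},\frac{T}{ka^2\eps^{4/7}}\Big).
\end{equation}

\begin{theorem}[\bf NLS]\label{thm:nls}
Assume {\rm(E)}, and let $\beta=-1/(8c_*)$ and $r=\gamma_*^{-1}(\rho_*/c_*,e_1)$. For each $L\ge1$ and all sufficiently small $\eps$, the solution of \eqref{nls} is smooth and has no zeros on $\R^n\times[t_0,L\eps^{4/7}]$. The function $u^\eps=(|\psi|^2,\eps\operatorname{Im}(\nabla\psi/\psi))$ satisfies
\begin{equation}\label{outer}
\|u^\eps(t)-u^0(t)\|_{L^\infty}\lesssim\eps^2\big(|t|+\eps^{4/7}\big)^{-3}\qquad(t_0\le t\le0).
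\end{equation}
Uniformly for $|X|\le L\eps^{6/7}$, $|y|\le L\eps^{2/7}$, and $|t|\le L\eps^{4/7}$,
\begin{equation}\label{inner}
u^\eps=u_*+y\cdot\nabla_yu^\flat(0)+r\,m^\eps+\OO(\eps^{4/7}).
\end{equation}
\end{theorem}

\begin{theorem}[\bf KP]\label{thm:kp}
Assume {\rm(K)}. Then $f''(u_*)\ne0$. For each $L\geq1$ and all sufficiently small $\eps$, the $H^\infty$ solution $u^\eps$ of \eqref{kp} with $u^\eps(t_0)=u^0(t_0)$ exists on $[t_0,L\eps^{4/7}]$. It satisfies \eqref{outer} and \eqref{inner} with $\beta=1$ and $r=1/f''(u_*)$.
\end{theorem}

At $t=0$, \eqref{outer} gives the rate $\eps^{2/7}$. This rate is sharp by \eqref{inner}, because $U(\cdot,0)$ is smooth while $u^0(\cdot,0)$ has a cube root cusp.

\subsection{Outline of the proof}

\begin{enumerate}
\item In \S\,\ref{sec:prelim} we expand the Euler solution about the pre-shock and introduce the norms.
\item In \S\,\ref{sec:first} we replace the cusp in this expansion by $m^\eps$. The required bounds on $U$ are proved in \S\,\ref{sec:profile}.
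\item In \S\,\ref{sec:trans} we prove the linear estimate and use it to improve the approximation.
\item In \S\,\ref{sec:energy} we compare with the exact solution and prove Theorem~\ref{thm:nls}. Theorem~\ref{thm:kp} follows in \S\,\ref{sec:kp}.
\end{enumerate}
We fix $L$ throughout, and we assume (E) until \S\,\ref{sec:kp}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Symbols}

We write $D_X,D_y,D_t$, or subscripts, for derivatives in the coordinates $(X,y,t)$. Cartesian derivatives are denoted by $\p$. Let
\[
d_0=(X^4+|y|^{12}+t^6)^{1/12},\qquad d=d_0+\delta .
\]
An $\eps$-dependent function $h$ belongs to $S^j$ on a given set if
\[
|D_X^bD_y^\alpha D_t^ih|\lesssim d^{\,j-3b-|\alpha|-2i}\qquad\text{for all }b,\alpha,i .
\]
We have $S^jS^{j'}\subset S^{j+j'}$ and $\eps^2=\delta^7\in S^7$. Since $\nabla_yP$ and $\p_tP$ have weight at least 1, the derivative $\p_1=D_X$ lowers the order by 3, while $\p_y$ and $\p_t$ lower it by at most 2. We use the sets
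\[
\mathcal C=\{0<d_0<d_1,\ t\le c_0d_0^2\},\qquad
\mathcal D=\{d_0<d_1,\ t\le L\delta^2\},\qquad
\mathcal D'=\mathcal D\cap\{d_0\ge K_0\delta\}.
\]
Here $c_0$ and $d_1$ are small, and $K_0$ is so large that $\mathcal D'\subset\mathcal C$. On $\mathcal C$, the classes $S^j$ are understood with $\delta=0$.

\subsection{Inversion of $\eta$}

Let $r_1=-\p_\xi v_1^\flat(0)$, which is nonzero.

\begin{lemma}\label{lem:inv}
On $\mathcal C$, the cubic $X=Tm_0-\frac k6m_0^3$ has a unique real root $m_0\in S^1$. The potential $\Phi^0$ extends from $t\le0$ to $\mathcal C$ in the form
\[
\Phi^0=\Phi_s+r_1W_0+E_0,\qquad W_0=\tfrac12Tm_0^2-\tfrac k8m_0^4,\qquad E_0\in S^5,
\]
where $\Phi_s$ is smooth in $(x,t)$ near the origin. Moreover, $D_XW_0=m_0$ and $D_tm_0+m_0D_Xm_0=0$.
\end{lemma}

\begin{proof}
For $t\le0$ we have $T\le0$, and $X=T=0$ only at the origin. So the cubic has one real root, and it is simple. By homogeneity and compactness this persists for $t\le c_0d_0^2$. The two identities follow by implicit differentiation.

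Where $d_0\sim s$, divide each variable by $s$ raised to its weight. Then \eqref{normal} becomes the cubic equation for $-\xi$, with an error that is $\OO(s)$ together with all its derivatives. The implicit function theorem gives a solution $\xi\in-m_0+S^2$. For $t\le0$ it is the only small solution, because $J>0$ off the origin.

The function $\Phi^\flat=\Phi^0(\eta,y,t)$ is smooth for $t\le0$, since by \eqref{euler} its first derivatives are expressed through $u^\flat$ and $\eta$. Extend it smoothly. Write $v_1^\flat=v_{1*}+h\cdot y-r_1\xi+O_2$. From $\p_\xi\Phi^\flat=Jv_1^\flat$ we get
\[
\p_\xi\big(\Phi^\flat-(v_{1*}+h\cdot y)\eta\big)=r_1\big(T\xi-\tfrac k2\xi^3\big)+O_4 .
\]
Integrate in $\xi$ and substitute $\xi\in-m_0+S^2$. This gives the claim, with $\Phi_s$ equal to $(v_{1*}+h\cdot y)x_1$ plus a smooth function of $(y,t)$.
\end{proof}

\subsection{The potential flow operator}

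For a potential $\Phi$, define
\[
\rho[\Phi]=g^{-1}\big(-\p_t\Phi-\tfrac12|\nabla\Phi|^2\big),\qquad\MM[\Phi]=\p_t\rho[\Phi]+\operatorname{div}(\rho[\Phi]\nabla\Phi).
\]
For the potentials used below, $\rho[\Phi]$ is well defined once $d_1$ and $\eps$ are small.

\begin{lemma}\label{lem:op}
We have $r_1=1/\gamma_*$. Let $\Phi=\Phi_s+r_1W+E$ with $W\in S^4$ and $E\in S^5$, and put $m=W_X$. Then
\begin{align}
(\rho[\Phi],\nabla\Phi)&\in u_*+y\cdot\nabla_yu^\flat(0)+rm+S^2,\label{uexp}\\
\MM[\Phi]&=\frac{2c_*r_1}{g'_*}(m_t+mm_X)+\NN[W,E],\label{Mexp}
\end{align}
where
\begin{equation}\label{N}
\NN[W,E]\in S^0,\qquad \NN[W+W',E]-\NN[W,E]\in\eps^2S^{-7}\quad\text{if }W'\in\eps^2S^{-3}.
\end{equation}
Finally, $\NN[W_0,E_0]\in\eps^2S^{-7}$ on $\mathcal D'$.
\end{lemma}

\begin{proof}
Give each derivative of $W$ or $E$ its symbol order as a weight. Let $[j]$ denote a finite sum of monomials of weight at least $j$ in $X,y,t$ and the derivatives of $W,E$, with coefficients that are smooth functions of $(X,y,t,DW,DE)$. Let ``lin'' denote a linear function of $y$ that does not depend on $W$ or $E$. With $v=\nabla\Phi$ and $\rho=\rho[\Phi]$, Taylor's formula gives
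\begin{equation}\label{vg}
v=-c_*e_1+r_1me_1+{\rm lin}+[2],\qquad g(\rho)=g_*+c_*r_1m+{\rm lin}+[2].
\end{equation}
By the definition of $\rho[\Phi]$,
\begin{equation}\label{wave}
-g'(\rho)\MM[\Phi]=\p_t^2\Phi+2v\cdot\nabla\p_t\Phi+v\cdot(\nabla^2\Phi)v-c^2\Delta\Phi .
\end{equation}
In the coordinates $(X,y,t)$, the only second derivatives of negative weight are $W_{XX}$, $W_{Xt}$, and $E_{XX}$. On the right of \eqref{wave}, the coefficient of $D_XD_t$ is $-2c_*+[1]$. Since $d(c^2)/dg=2\gamma-2$, the coefficient of $D_X^2$ is
\[
(\p_tX+v\cdot\nabla X)^2-c^2|\nabla X|^2=-2c_*(\gamma_*r_1m+\Lambda\cdot y)+[2]
\]
for a fixed vector $\Lambda$. Therefore
\[
\MM[\Phi]=\frac{2c_*r_1}{g_*'}\big(m_t+(\gamma_*r_1m+\Lambda\cdot y)m_X\big)+[0].
\]
Any expression $[0]$ satisfies \eqref{N}, because replacing one occurrence of $W$ by $W'$ gains a factor $\eps^2d^{-7}$.

Now take $(W,E)=(W_0,E_0)$ and $t\le0$, so that $\MM=0$. Then $((\gamma_*r_1-1)m_0+\Lambda\cdot y)D_Xm_0$ is bounded and homogeneous of weight $-1$, so it vanishes. Hence $\gamma_*r_1=1$ and $\Lambda=0$, which proves \eqref{Mexp}. Formula \eqref{uexp} follows from \eqref{vg}. Its linear term is identified by comparison with $u^0=u^\flat$ at $\xi\in-m_0+S^2$.

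Finally, $\NN[W_0,E_0]$ lies in $S^0$ on $\mathcal C$ and vanishes for $t\le0$. Taylor's formula of order four in $t$, applied to each derivative, puts it in $\delta^8S^{-8}\subset\eps^2S^{-7}$ on $\mathcal D'$.
\end{proof}

\subsection{Norms}

For $t_0\le t\le L\delta^2$, set
\[
\sigma=(L+1)\delta^2-t,\qquad\theta=\eps^2\sigma^{-7/2},\qquad\iota=\sigma^{-1/2}+\delta^2\sigma^{-2}.
\]
Then $\delta^2\le\sigma\lesssim d^2$, and
\begin{equation}\label{scales}
\theta\le1,\qquad\sigma^{1/2}\theta\le\delta,\qquad\eps\sigma^{-3/2}\le\delta^{1/2},\qquad\int_{t_0}^{L\delta^2}\iota\,dt\lesssim1 .
\end{equation}
Choose $\tilde q\in C_c^\infty(\R^{n-1})$ equal to $q$ for $|y|\le d_1$, and let $\Gamma_l=\p_{y_l}+(\p_{y_l}\tilde q)\p_1$. Since $\Gamma_lX\in S^2$, these commuting fields map $S^j$ to $S^{j-1}$. With $\p^\alpha$ a spatial derivative, define
\[
Z^{\alpha\nu}=\sigma^{(3|\alpha|+|\nu|)/2}\,\p^\alpha\Gamma^\nu,\qquad
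\|h\|_s=\sigma^{-(n+2)/4}\sum_{|\alpha|+2|\nu|\le s}\|Z^{\alpha\nu}h\|_{L^2}.
\]
We call $|\alpha|+2|\nu|$ the \emph{order} of $Z^{\alpha\nu}$, and $(|\nu|,|\alpha|)$ its \emph{level}. Levels are ordered lexicographically. A commutator $[\Gamma_l,\p_{l'}]$ is a smooth bounded multiple of $\p_1$, so reordering a product of fields creates only terms of lower level and order. Sobolev's inequality in the variables $\sigma^{-3/2}(x_1-\tilde q(y))$ and $\sigma^{-1/2}y$ gives
\begin{equation}\label{sob}
\|h\|_{L^\infty}\lesssim\|h\|_4 .
\end{equation}

We write $h\in\HH(\omega)$ if $\|h(t)\|_s\lesssim\omega(t)$ for every $s$. By \eqref{sob}, $\HH(\omega)\HH(\omega')\subset\HH(\omega\omega')$. A spatial derivative maps $\HH(\omega)$ to $\HH(\sigma^{-3/2}\omega)$.

\section{The first approximation}\label{sec:first}

By Proposition~\ref{prop:U} and scaling, there is a function $W^\eps(X,T)$ with $W^\eps_X=m^\eps$ such that, for $K_0$ large,
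\begin{equation}\label{W}
m^\eps_t+m^\eps m^\eps_X+\beta\eps^2m^\eps_{XXX}=0,\qquad W^\eps\in S^4\text{ on }\mathcal D,\qquad W^\eps-W_0\in\eps^2S^{-3}\text{ on }\mathcal D'.
\end{equation}
Here we used that $|T|+\delta^2\sim|t|+|y|^2+\delta^2$ when $t\le L\delta^2$.

Let $\chi_\delta$ be a smooth function of $d_0/\delta$, equal to 1 for $d_0\le K_0\delta$ and to 0 for $d_0\ge2K_0\delta$. Let $\chi$ be a fixed spacetime cutoff, equal to 1 near the origin and supported in $\{d_0<d_1,\ t>t_0\}$. Away from the origin, extend $\Phi^0$ smoothly to small $t>0$, consistently with Lemma~\ref{lem:inv} and with the constant state at infinity. Define
\begin{equation}\label{Phi}
\Phi^{\rm loc}=\Phi_s+r_1W^\eps+(1-\chi_\delta)E_0,\qquad\bar\Phi=\chi\Phi^{\rm loc}+(1-\chi)\Phi^0,
\end{equation}
\[
\bar\rho=\rho[\bar\Phi]+\chi\kappa\eps^2m^\eps_{XX},\qquad\kappa=\frac{r_1}{4c_*g_*'},\qquad\bar u=(\bar\rho,\bar v)=(\bar\rho,\nabla\bar\Phi).
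\]
Then $\bar u(t_0)=u^0(t_0)$. Away from the origin, all derivatives of $\bar u$ are bounded. Since $\eps^2m^\eps_{XX}\in S^2$, formula \eqref{uexp} gives
\begin{equation}\label{ubar}
\bar u\in u_*+y\cdot\nabla_yu^\flat(0)+rm^\eps+S^2\qquad\text{near the origin}.
\end{equation}
For $t\le0$ we also have
\begin{equation}\label{ubar0}
|\bar u-u^0|\lesssim\eps^2\sigma^{-3}.
\end{equation}
Indeed, this follows from \eqref{W} where $\chi_\delta=0$, and elsewhere both functions are $u_*+\OO(\delta)$.

\begin{proposition}\label{prop:first}
$\RR(\bar u)\in\HH(\theta)$.
\end{proposition}

\begin{proof}
We first work near the origin, where $\chi=1$. By \eqref{Mexp},
\[
\p_t\bar\rho+\operatorname{div}(\bar\rho\bar v)\in\frac{2c_*r_1}{g_*'}(m_t^\eps+m^\eps m^\eps_X)-c_*\kappa\eps^2m^\eps_{XXX}+\NN[W^\eps,(1-\chi_\delta)E_0]+\eps^2S^{-7}.
\]
The first two terms cancel by \eqref{W}, since $\beta=-1/(8c_*)$. Where $d_0\le2K_0\delta$, the third term lies in $S^0=\eps^2S^{-7}$. Elsewhere $\chi_\delta=0$, and it lies in $\eps^2S^{-7}$ by \eqref{N}, \eqref{W}, and the last statement of Lemma~\ref{lem:op}.

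The velocity component of $\RR(\bar u)$ is the gradient of
\[
g(\bar\rho)-g(\rho[\bar\Phi])-\frac{\eps^2}2\frac{\Delta\sqrt{\bar\rho}}{\sqrt{\bar\rho}}\in\Big(g_*'\kappa-\frac{r_1}{4c_*}\Big)\eps^2m^\eps_{XX}+\eps^2S^{-4}=\eps^2S^{-4},
\]
where we used \eqref{ubar}. Thus $\RR(\bar u)\in\eps^2S^{-7}$ near the origin.

Away from the origin, $\RR(\bar u)$ is supported in a fixed ball and is $\OO(\eps^2)$ with all derivatives. This uses \eqref{W} and the fact that $\MM[\Phi^0]$ vanishes to infinite order at $t=0$. Since $\|d^{-7}\|_{L^2_x}\lesssim\sigma^{-7/2+(n+2)/4}$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:bg}
Let $\lambda=\bar v_1+c(\bar\rho)$. Then $|Z^{\alpha\nu}\bar u|\lesssim\sigma^{1/2}$ for $(\alpha,\nu)\ne0$, and
\begin{gather}
|\p_t\bar u|+|\nabla_y\bar u|+|\p_1\bar u-r\p_1\lambda|+|\bar u-u_*||\p_1\lambda|\lesssim\iota,\label{good}\\
-\sigma^{-1}-C\iota\le\p_1\lambda\le C\iota.\label{rate}
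\end{gather}
\end{lemma}

\begin{proof}
Only a neighborhood of the origin matters. The derivative of $v_1+c$ in the direction $r$ at $u_*$ is $r_1\gamma_*=1$. So \eqref{ubar} gives $\p_1\lambda\in m_X^\eps+S^{-1}$, as well as the first bound and \eqref{good}.

For $t\le-K_0^2\delta^2$ we have $-1/|t|\le D_Xm_0<0$. Both $m_X^\eps-D_Xm_0=\OO(\eps^2\sigma^{-9/2})$ and $1/|t|-1/\sigma$ are $\OO(\delta^2\sigma^{-2})$. At later times, $|m^\eps_X|\lesssim\delta^{-2}\lesssim\iota$. This proves \eqref{rate}.
\end{proof}

\section{Transversality}\label{sec:trans}

By \eqref{good}, the only part of $\nabla\bar u$ whose supremum is not uniformly integrable in time is $r\p_1\lambda$. If $\lambda'\in\{-c_*,-2c_*\}$ is one of the slow speeds, then
\[
\p_1\lambda=\frac1{\lambda'}(\p_t+\lambda'\p_1)\lambda+\OO(\iota).
\]
This is the exchange of a space derivative for a time derivative from~\cite{NSV}. It shows that a bounded function of $\lambda$ can serve as an integrating factor for the slow waves. We apply it to the linearized Euler operator
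\[
\LL w=\p_tw+\sum_lA^l(\bar u)\p_lw+\sum_l\big(w\cdot\nabla_uA^l(\bar u)\big)\p_l\bar u .
\]

\begin{proposition}[Linear estimate]\label{prop:trans}
Let $p\ge1$ and $F\in\HH(\theta^p)$. The solution of $\LL w=F$, $w(t_0)=0$, belongs to $\HH(\sigma\theta^p)$. If the velocity component of $F$ is curl free, so is that of $w$.
\end{proposition}

\begin{proof}
For fixed $\eps$ the system is symmetrizable with smooth coefficients, so $w$ exists in $H^\infty$. Since $\operatorname{curl}\bar v=0$, the curl of the velocity component of $w$ solves a linear transport system forced by the curl of that of $F$. This proves the last claim.

We show by induction on the level $(j,i)=(|\nu|,|\alpha|)$ that
\begin{equation}\label{ind}
\|\p^\alpha\Gamma^\nu w\|_{L^2}\lesssim\sigma\mu,\qquad\mu=\theta^p\sigma^{(n+2)/4-(3i+j)/2}.
\end{equation}
Fix $\nu$, and put $w_\alpha=\p^\alpha\Gamma^\nu w$ for $|\alpha|=i$. Commuting gives
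\begin{equation}\label{comm}
\LL w_\alpha+\sum_{l,l'}\alpha_{l'}\,\p_{l'}\big(A^l(\bar u)\big)\,w_{\alpha-e_{l'}+e_l}=G_\alpha .
\end{equation}
Here $G_\alpha$ consists of $\p^\alpha\Gamma^\nu F$ and of terms of lower level in $w$, which are of two kinds. In the first kind, there is one extra spatial derivative and at least one field falls on $\bar u$. By Lemma~\ref{lem:bg} this costs $\sigma^{-3/2}\sigma^{1/2}$. In the second kind, a field $\Gamma$ has been replaced by $\p_1$, which costs the same. By induction, $\|G_\alpha\|_{L^2}\lesssim\mu$.

For a constant $K$ to be chosen, set
\[
\omega=2-\tanh(K\lambda)\in[1,3],\qquad\mathcal E=\sum_{|\alpha|=i}\int\omega\,w_\alpha\cdot B(\bar u)w_\alpha\,dx .
\]
Differentiate $\mathcal E$ and integrate by parts. By \eqref{good}, at the cost of $\OO(\iota\mathcal E)$ we may discard $\p_t\bar u$ and $\nabla_y\bar u$, replace $\p_1\bar u$ by $r\p_1\lambda$, and freeze at $u_*$ any coefficient of $\p_1\lambda$. In particular, $\p_1\omega$ may be replaced by $-K\p_1\lambda$. We obtain
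\begin{equation}\label{dE}
\mathcal E'\le\int(-\p_1\lambda)\big(\omega\,\mathcal Q-K\mathcal T\big)\,dx+C\iota\,\mathcal E+C\mu\,\mathcal E^{1/2},
\end{equation}
where $\mathcal T=-\sum_\alpha w_\alpha\cdot BA^1w_\alpha$ and
\[
\mathcal Q=\sum_\alpha w_\alpha\cdot\Big(-(BA^1)'w_\alpha+2B(w_\alpha\cdot\nabla_uA^1)r+2\alpha_1\sum_lB(A^l)'w_{\alpha-e_1+e_l}\Big).
\]
In these two quadratic forms, all matrices are evaluated at $u_*$, and a prime means $r\cdot\nabla_u$.

Because the slow speeds are strictly negative, $\mathcal T\ge0$, and $\mathcal T$ vanishes only when every $w_\alpha$ is a multiple of $r$. We compute $\mathcal Q$ on that subspace. Since $A^1r=0$ and the corresponding simple eigenvalue has derivative 1 in the direction $r$,
\[
r\cdot(BA^1)'r=r\cdot B(A^1)'r=r\cdot Br .
\]
For $l\ne1$, \eqref{R} shows that $(A^l)'r$ is a multiple of $(0,e_l)$, so $r\cdot B(A^l)'r=0$. Hence $\mathcal Q=\sum(2\alpha_1+1)\,w_\alpha\cdot Bw_\alpha$ on the kernel of $\mathcal T$. By Cauchy--Schwarz there is $C_i>0$ such that, on the whole space,
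\[
\mathcal Q\le(2i+2)\sum_\alpha w_\alpha\cdot Bw_\alpha+C_i\mathcal T .
\]
Take $K=3C_i$. Then \eqref{dE}, \eqref{good}, and \eqref{rate} give
\[
(\mathcal E^{1/2})'\le\Big(\frac{i+1}\sigma+C\iota\Big)\mathcal E^{1/2}+C\mu,
\qquad\text{so}\qquad
\sigma^{i+1}\mathcal E^{1/2}(t)\lesssim\int_{t_0}^t\sigma^{i+1}\mu\,dt'.
\]
The exponent of $\sigma$ in the integrand is at most $1-\frac72+\frac54<-1$. The integral is therefore $\OO(\sigma^{i+2}\mu)$, which proves \eqref{ind}.
\end{proof}

\begin{proposition}[Higher order approximations]\label{prop:N}
For every $N\ge1$ and small $\eps$, there is $u_N=(\rho_N,v_N)\in\bar u+\HH(\sigma\theta)$ with $u_N(t_0)=u^0(t_0)$, $\operatorname{curl}v_N=0$, and $\RR(u_N)\in\HH(\theta^N)$.
\end{proposition}

\begin{proof}
Take $u_1=\bar u$. Given $u_p$, solve $\LL w=-\RR(u_p)$ with zero data, and set $u_{p+1}=u_p+w$. The velocity component of $\RR(u_p)$ is curl free. So Proposition~\ref{prop:trans} gives $w\in\HH(\sigma\theta^p)$ and $\operatorname{curl}v_{p+1}=0$. The density stays bounded below, since $\sigma\theta\le\delta^2$. We have
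\[
\RR(u_{p+1})=\RR(u_p+w)-\RR(u_p)-\LL w .
\]
Each first order term on the right contains $w$, a factor from $\HH(\sigma\theta)$, and one spatial derivative. Such terms lie in $\HH(\sigma^{1/2}\theta^{p+1})$. Each dispersive term contains $\eps^2$, $w$, and three spatial derivatives, so it lies in $\HH(\eps^2\sigma^{-9/2}\sigma\theta^p)=\HH(\theta^{p+1})$.
\end{proof}

\section{Estimates for the remainder}\label{sec:energy}

\subsection{The complex velocity}

After removing a time-dependent phase, \eqref{nls} is a semilinear equation for $\psi-\sqrt{\rho_\infty}$. It has a unique local $H^\infty$ solution, which continues as long as it stays bounded. While $\psi\ne0$, we follow \cite{BDD,BDS} and use
\[
z=-i\eps\nabla\psi/\psi=v-\tfrac{i\eps}2\nabla\log\rho,\qquad\p_tz+z\cdot\nabla z+g'(\rho)\nabla\rho-\tfrac{i\eps}2\Delta z=0 .
\]
Let $z_N=v_N-\frac{i\eps}2\nabla\log\rho_N$, and write $\RR(u_N)=(R_0,R')$. Since $v_N$ is a gradient, $(\rho_N,z_N)$ solves the equation for $z$ with error $R_z=R'-\frac{i\eps}2\nabla(R_0/\rho_N)$. By \eqref{scales}, $R_z\in\HH(\theta^N)$. The difference $Y=(\tilde\rho,\tilde z)=(\rho-\rho_N,z-z_N)$ vanishes at $t_0$ and satisfies
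\begin{subequations}\label{diff}
\begin{align}
\p_t\tilde\rho+v\cdot\nabla\tilde\rho+\rho\operatorname{div}\operatorname{Re}\tilde z&=-\operatorname{Re}\tilde z\cdot\nabla\rho_N-\tilde\rho\operatorname{div}v_N-R_0,\\
\p_t\tilde z+z\cdot\nabla\tilde z+g'(\rho)\nabla\tilde\rho-\tfrac{i\eps}2\Delta\tilde z&=-\tilde z\cdot\nabla z_N-\big(g'(\rho)-g'(\rho_N)\big)\nabla\rho_N-R_z .
\end{align}
\end{subequations}
The operator $i\operatorname{Im}z\cdot\nabla-\frac{i\eps}2\Delta=-\frac{i\eps}2\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot\,)$ is skew-adjoint in $L^2(\rho\,dx)$. The rest of the left side is symmetrized by $B$. So the left side of \eqref{diff} admits the usual $L^2$ estimate, with growth rate $C\|\nabla(\rho,v)\|_{L^\infty}$.

\subsection{Proof of Theorem~\ref{thm:nls}}

We make the bootstrap assumption
\begin{equation}\label{boot}
\|Y\|_9\le\delta^{1/2}\sigma^{1/2}.
\end{equation}
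By \eqref{sob}, for small $\eps$ the values of $(\rho,z)$ stay close to the range of $u^0$. Lemma~\ref{lem:bg}, Proposition~\ref{prop:N}, and \eqref{scales} give
\[
|Z^{\alpha\nu}(\rho_N,z_N)|\le C\sigma^{1/2}\quad\text{for }(\alpha,\nu)\ne0,\qquad\|\nabla(\rho_N,z_N)\|_{L^\infty}\le|r|\sigma^{-1}+C\iota .
\]
In this subsection, $C$ may depend on $N$. For $i+2j\le9$, let
\[
\mathsf e_{ji}^2=\sigma^{-(n+2)/2}\sum_{|\alpha|=i,\,|\nu|=j}\int g'(\rho)|Z^{\alpha\nu}\tilde\rho|^2+\rho\,|Z^{\alpha\nu}\tilde z|^2\,dx .
\]
Apply $Z^{\alpha\nu}$ to \eqref{diff}. In the commutators, split each coefficient into its value at $(\rho_N,z_N)$ and a remainder. Besides the forcing, the following terms arise.

\emph{Linear terms of the same level.} They come from one spatial derivative of $(\rho_N,z_N)$, or from the time derivative of a power of $\sigma$. Together with the basic $L^2$ estimate, they contribute a growth rate $M/\sigma+C\iota$. Here $M$ depends only on $g$ and on a compact set containing the range of $u^0$. In particular, it does not depend on $N$.

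\emph{Linear terms of lower level.} Those from the first order part have size $C/\sigma$, exactly as for $G_\alpha$ in \eqref{comm}. In $\eps[Z^{\alpha\nu},\Delta]$, one field $\Gamma$ is replaced by at most two spatial derivatives. This lowers the level and does not raise the order. It costs $\eps\sigma^{1/2}\sigma^{-3}\le\sigma^{-1}$.

\emph{Nonlinear terms.} Each is at most $C\sigma^{-3/2}$ times a product of two or more factors $ZY$. Each factor has order at most 9, and the total order is at most 10. So all factors but one have order at most 5, and \eqref{sob} applies to them. By \eqref{boot}, these terms contribute $C\delta^{1/2}\sigma^{-1}\|Y\|_9$.

Altogether,
\begin{equation}\label{eji}
\mathsf e_{ji}'\le\Big(\frac M\sigma+C\iota\Big)\mathsf e_{ji}+\frac C\sigma\sum_{(j',i')<(j,i)}\mathsf e_{j'i'}+\frac{C\delta^{1/2}}\sigma\|Y\|_9+C\theta^N .
\end{equation}
Fix $N$ with $\frac72N>M+\frac32$. Let $\mathsf e=\sum\kappa_{ji}\mathsf e_{ji}\sim\|Y\|_9$, where the constants $\kappa_{ji}>0$ decrease sufficiently fast with the level. For small $\eps$, \eqref{eji} gives
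\[
\mathsf e'\le\Big(\frac{M+1/2}\sigma+C\iota\Big)\mathsf e+C\theta^N .
\]
By Gr\"onwall's inequality and \eqref{scales},
\begin{equation}\label{final}
\|Y\|_9\lesssim\sigma^{-M-1/2}\int_{t_0}^t\sigma^{M+1/2}\theta^N\,dt'\lesssim\sigma\theta^N\le\delta\sigma^{1/2}.
\end{equation}
This improves \eqref{boot}. Hence $|\psi|$ stays bounded above and below, and the solution exists up to $t=L\delta^2$. By \eqref{sob} and Proposition~\ref{prop:N},
\[
|u^\eps-\bar u|\lesssim\sigma\theta=\eps^2\sigma^{-5/2}\le\eps^{4/7}.
\]
Now \eqref{ubar0} gives \eqref{outer}, and \eqref{ubar} gives \eqref{inner}. \qed

\begin{remark}
Once $N$ is fixed, the proof uses finitely many derivatives. In (E), smoothness can therefore be replaced by $C^s$ regularity, where $s$ depends only on $g$ and on a compact set containing the range of $u^0$.
\end{remark}

\section{The KP equations}\label{sec:kp}

We now assume (K) and prove Theorem~\ref{thm:kp}.

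\subsection{The first approximation}

Near the origin, define a potential with $\p_1\Phi^0=u^0$ by integrating $\p_\xi\Phi^\flat=Ju^\flat$. Let
\[
\MM[\Phi]=\p_t\p_1\Phi+\p_1f(\p_1\Phi)-\varsigma\p_y^2\Phi .
\]
For $t<0$, $\MM[\Phi^0]$ does not depend on $x_1$. It is smooth in $(y,t)$ up to $t=0$, as one sees at a fixed $x_1\ne0$. Adding a smooth function of $(y,t)$ to $\Phi^0$, we may assume that it vanishes.

Lemma~\ref{lem:inv} holds with $u$ in place of $v_1$. In the notation of the proof of Lemma~\ref{lem:op}, $\p_y^2\Phi=[0]$, and
\[
\MM[\Phi_s+r_1W+E]=r_1\Big(m_t+\big(f'(u_*)+\Lambda y+f''(u_*)r_1m\big)m_X\Big)+[0].
\]
The same homogeneity argument gives $f'(u_*)=0$, $\Lambda=0$, and $f''(u_*)r_1=1$. Define $\Phi^{\rm loc}$ by \eqref{Phi} with $\beta=1$. As in Proposition~\ref{prop:first},
\begin{equation}\label{kploc}
\MM[\Phi^{\rm loc}]+\eps^2\p_1^4\Phi^{\rm loc}\in\eps^2S^{-7}.
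\end{equation}

It remains to handle the nonlocal term. By (K), $u^{\rm far}=u^0-\p_1(\chi\Phi^0)$ belongs to $C^2([t_0,0];H^\infty)$, and
\[
\KK u^{\rm far}=\p_tu^0+\p_1f(u^0)-\varsigma\p_y^2(\chi\Phi^0)\in C^1([t_0,0];H^\infty).
\]
Both functions vanish near the origin. Extend $u^{\rm far}$ to $t>0$ by its first order Taylor polynomial in $t$. Since $\KK$ is closed, $\KK u^{\rm far}$ is extended in the same way. Set $\bar u=\p_1(\chi\Phi^{\rm loc})+u^{\rm far}$.

Let $R$ be the error of $\bar u$ in \eqref{kp}. Near the origin it is given by \eqref{kploc}. Elsewhere it is $\OO(\eps^2+\max(t,0))$ in every $H^s$. For $t>0$ we have $\sigma^{-(n+2)/4}t=t/\sigma\lesssim1\lesssim\theta$. Hence $R\in\HH(\theta)$. The bounds \eqref{ubar} and \eqref{ubar0}, and those of Lemma~\ref{lem:bg} with $\lambda=f'(\bar u)$, hold as before.

\subsection{The remainder}

The operator $\KK-\eps^2\p_1^3$ is a skew-adjoint Fourier multiplier, and $\KK u^0(t_0)\in H^\infty$. The energy method gives a unique local solution $u^\eps\in C^1_tH^\infty$, which continues while its $W^{1,\infty}$ norm is bounded (see~\cite{IN}). The difference $Y=u^\eps-\bar u$ has zero data and solves
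\[
\p_tY+\p_1\big(f(\bar u+Y)-f(\bar u)\big)+\eps^2\p_1^3Y-\KK Y=-R .
\]
We repeat the proof of \eqref{eji} under \eqref{boot}, with $|Z^{\alpha\nu}Y|^2$ as the energy density. The field $\Gamma$ commutes with $\p_1^3$. The commutator $[\Gamma,\KK]=-\varsigma(2\tilde q''\p_y+\tilde q''')$ is local, and it produces terms of lower level and of size $C/\sigma$.

Up to $\OO(\iota)$, the terms of the same level give $\|\p^\alpha\Gamma^\nu Y\|_{L^2}$ the growth rate $(\alpha_1+\frac12)\sup(-\p_1\lambda)$. By \eqref{rate}, this is at most $(i+\frac12)/\sigma+C\iota$. The factor $\sigma^{-1+(3i+j)/2}$ in $\mathsf e_{ji}$ adds $(1-\frac{3i+j}2)/\sigma$. So \eqref{eji} holds with $M=\frac32$ and $N=1$.

Since $\frac72>M+\frac32$, no correctors are needed and \eqref{final} follows. The bootstrap closes, and we conclude as in \S\,\ref{sec:energy}. \qed

\appendix
\section{}

\subsection{The universal profile}\label{sec:profile}

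We need bounds on all derivatives of $U$ that are uniform as $T\to-\infty$, so we construct $U$ directly. Let $U_0$ be the real root of $X=TU_0-\frac16U_0^3$, where that root is unique. Let $\dd=1+|X|^{1/3}+|T|^{1/2}$.

\begin{proposition}\label{prop:U}
The function $U$ solves $U_T+UU_X+\frac1{12}U_{XXX}=0$. It has a smooth primitive $\mathcal W$ in $X$ such that, for each $T_1$,
\[
\big|\p_X^b\p_T^i\big(\mathcal W-\tfrac12TU_0^2+\tfrac18U_0^4\big)\big|\lesssim\dd^{-3-3b-2i}\qquad\text{for }T\le T_1\text{ and }\dd\text{ large}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction.} Fix $T_1$. Choose a smooth $\bar U$ on $\{T\le T_1\}$ equal to $U_0$ outside a compact set, so that $|\p_X^b\bar U|\lesssim\dd^{1-3b}$. The function $\bar U+V$ solves KdV if
\begin{equation}\label{V}
V_T+(\bar UV)_X+VV_X+\tfrac1{12}V_{XXX}=F:=-\bar U_T-\bar U\bar U_X-\tfrac1{12}\bar U_{XXX}.
\end{equation}
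Here $|\p_X^bF|\lesssim\dd^{-8-3b}$. With $V_b=\p_X^bV$ and $\Sigma=1+|T|$, we construct a solution satisfying
\begin{equation}\label{Vb}
\|X^jV_b\|_{L^2}\lesssim\Sigma^{-\frac94-\frac32(b-j)}\qquad(0\le j\le b+1).
\end{equation}

For large $R$, solve \eqref{V} with $V(\cdot,-R)=0$ and with $\bar U$ on the left replaced by $R\tanh(\bar U/R)$. The coefficients are now bounded. Parabolic regularization gives an $H^\infty$ solution, which continues while its $H^2$ norm is bounded. For $T\ge-R$, the new coefficient, still called $\bar U$, obeys the same derivative bounds uniformly in $R$. For $T\le-T_0$ with $T_0$ large, it inherits from $U_0$ the inequalities
\begin{equation}\label{sign}
0\le-\bar U_X\le-\bar U/X\le1/|T|.
\end{equation}
It suffices to prove \eqref{Vb} uniformly in $R$ and pass to a locally convergent subsequence. For fixed $R$, the computation below with truncated weights shows that the norms are finite.

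\emph{Step 2: weighted estimates.} We have
\[
\frac12\frac d{dT}\|X^jV_b\|_{L^2}^2=\int\Big(j\frac{\bar U}X-\big(b+\tfrac12\big)\bar U_X\Big)X^{2j}V_b^2+\int X^jV_b\,\big(G-X^j\p_X^b(VV_X)\big),
\]
\[
G=X^j\p_X^bF-\sum_{i=2}^{b+1}\binom{b+1}iX^j\,\p_X^i\bar U\,V_{b+1-i}+\tfrac1{12}[\p_X^3,X^j]V_b .
\]
We use induction on $j$, and on $b$ for fixed $j$. Since $|\p_X^i\bar U|\lesssim\Sigma^{-1}\dd^{-3(i-1)}$, this factor absorbs $\min(j,i-1)$ powers of $X$. Hence $\|G\|_{L^2}$ is at most $C\Sigma^{-1}$ times the right side of \eqref{Vb}. For $T\le-T_0$, \eqref{sign} bounds the coefficient in the first integral by $(b-j+\frac12)_+/|T|$. Moreover,
\[
(b-j+\tfrac12)_+<\tfrac94+\tfrac32(b-j).
\]
So Gr\"onwall's inequality gives \eqref{Vb} once the nonlinear term is controlled.

Let $j=0$. The nonlinear term is $\OO(\|V_X\|_{L^\infty}\|V_b\|_{L^2}^2)$. As long as $T\le-T_0$ and $\|V_X\|_{L^\infty}\le|T|^{-2}$, we obtain \eqref{Vb}, and hence $\|V_X\|_{L^\infty}\lesssim|T|^{-9/2}$. This bootstrap closes if $T_0$ is large. On $[-T_0,T_1]$ we use, as in~\cite{BS}, the KdV invariants
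\[
I_0=\int V^2,\qquad I_1=\int V_X^2-4V^3,\qquad I_2=\int V_{XX}^2-20VV_X^2+20V^4 .
\]
Only $F-(\bar UV)_X$ contributes to $dI_b/dT$. The terms in which $\bar U$ is not differentiated add up to $-\int\bar U\p_X(\text{density of }I_b)$, and we integrate this by parts. The Gagliardo--Nirenberg inequalities then give, successively for $b=0,1,2$, that $\|V_b\|^2_{L^2}\le 2I_b+C$ and $|dI_b/dT|\lesssim1+\|V_b\|_{L^2}^2$. This bounds the $H^2$ norm, and therefore every $H^b$ norm.

Let $j\ge1$. In a term $X^jV_iV_{i'}$ with $i\le i'$ and $i+i'=b+1$, put $j_1=\min(j,i+1)$. Estimate $X^{j_1}V_i$ in $L^2$ and $X^{j-j_1}V_{i'}$ in $L^\infty$. By induction, the result is at most $C\Sigma^{-9/2}$ times either the right side of \eqref{Vb} or $\|X^jV_b\|_{L^2}$. On $[-T_0,T_1]$, the bound $|\bar U|\lesssim1+|X|$ controls the first integral. This proves \eqref{Vb}.

\emph{Step 3: pointwise bounds.} Sobolev's inequality and \eqref{Vb} give $|V_b|\lesssim\Sigma^{-3/2}\dd^{-3-3b}$. By \eqref{V}, the function $H=V_T+(\bar UV)_X$ then satisfies $|\p_X^bH|\lesssim\dd^{-8-3b}$. For large $\dd$, use $(U_0,T)$ as coordinates, and let $\mathsf J=\frac12U_0^2-T\sim\dd^2$. At fixed $U_0$ we have $\p_T(\mathsf JV)=\mathsf JH$, so
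\[
V=\mathsf J^{-1}\int_{-\infty}^T\mathsf JH\,dT'.
\]
Differentiating with $\p_{U_0}=-\mathsf J\p_X$, and then using \eqref{V}, we get $|\p_X^b\p_T^iV|\lesssim\dd^{-6-3b-2i}$.

Write $U=\bar U+V$ for the solution just built. Let $\mathcal W$ be the potential of the closed form $U\,dX-(\frac12U^2+\frac1{12}U_{XX})\,dT$, normalized so that for large $\dd$
\[
\mathcal W-\tfrac12TU_0^2+\tfrac18U_0^4=-\int_{-\infty}^T\big(\tfrac12U^2-\tfrac12U_0^2+\tfrac1{12}U_{XX}\big)(X,T')\,dT'.
\]
The stated bounds follow. The $L^2$ distance between two such solutions is $\OO(|T|^{-9/4})$. For $T\le-T_0$ its growth rate is at most $\frac1{2|T|}+C|T|^{-9/2}$, so it vanishes. Thus $U$ does not depend on $T_1$.

\emph{Step 4: identification.} We use the Galilean symmetry as in \cite{Su,Du}. The difference of the two sides of \eqref{P12} is
\[
\Pi=X-TU+\tfrac1{480}\,\frac{\delta I_2}{\delta U}.
\]
The operator $\p_T+U\p_X+\frac1{12}\p_X^3$ annihilates $X-TU$. It also annihilates the variational derivative of any KdV invariant. Hence $\frac d{dT}\|\Pi\|^2_{L^2}=\int U_X\Pi^2$. By Step 3, $|\Pi|\lesssim\dd^{-4}$ and $\sup_XU_X\lesssim\Sigma^{-9/2}$. Integrating from $T=-\infty$ gives $\Pi=0$. Finally, $U=U_0+\OO(|X|^{-2})$ for fixed $T$, so $U$ has the asymptotics stated after \eqref{P12}.
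\end{proof}

\subsection{Solutions satisfying (E)}\label{sec:examples}

Let $g$ be analytic and $\rho_*>0$. Following the idea of~\cite{Al1}, we solve an equation in which the cusp is unfolded. Use $s=v_1+c_*$ as a coordinate, and let $\Theta(s,y,t)=x_1v_1-\Phi$. Then $x_1=\Theta_s$, $\nabla_y\Phi=-\nabla_y\Theta$, and $\p_t\Phi=-\Theta_t$. Write the right side of \eqref{wave} as $G^{\mu\nu}\p_\mu\p_\nu\Phi$. With $i,j$ ranging over $t$ and $y$, the equation $\MM[\Phi]=0$ becomes
\[
G^{11}-2G^{1i}\Theta_{si}+G^{ij}(\Theta_{si}\Theta_{sj}-\Theta_{ss}\Theta_{ij})=0 .
\]
Give $s$ weight 1, and look for a formal series
\[
\Theta=(g_*+\tfrac12c_*^2)t+\tfrac12\gamma_*ts^2-s^2|y|^2-s^4+(\text{weight}\ge5).
\]
The equation reads $\Theta_{st}=\gamma_*s+(\text{weight}\ge2)$. The part of $\Theta$ of weight $w$ enters the left side at weight $w-3$, and the right side at weight at least $w-2$. So the series can be found recursively.

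The hyperplane $t=s$ is noncharacteristic at the origin. Take Cauchy data on it from a high Taylor polynomial of the series. The Cauchy--Kovalevskaya theorem gives an analytic solution with the same leading terms. With $\xi=-s$ we have $J=-\gamma_*t+2|y|^2+12\xi^2+O_3$, so this is a local Euler flow with a nondegenerate pre-shock.

Finally, choose smooth irrotational data at $t=0$, with positive density, that agree with this flow on an annulus around the origin and equal $(\rho_\infty,0)$ for large $|x|$. Solve backward for a short time. By finite speed of propagation, the two solutions agree on a smaller annulus. Gluing them there gives a solution satisfying (E).

\begin{thebibliography}{99}
\bibitem{AS} L.~Abbrescia and J.~Speck, \emph{The emergence of the singular boundary from the crease in 3D compressible Euler flow}, arXiv:2207.07107.
\bibitem{Al1} S.~Alinhac, \emph{Explosion g\'eom\'etrique pour des syst\`emes quasi-lin\'eaires}, Amer. J. Math. 117 (1995).
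\bibitem{Al2} S.~Alinhac, \emph{Blowup of small data solutions for a class of quasilinear wave equations in two space dimensions, II}, Acta Math. 182 (1999).
\bibitem{Al3} S.~Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001).
\bibitem{ACG} J.~Anderson, S.~Chaturvedi, and C.~Graham, \emph{Shock formation in 1D conservation laws II: Vanishing viscosity}, preprint (2025).
\bibitem{BDD} S.~Benzoni-Gavage, R.~Danchin, and S.~Descombes, \emph{On the well-posedness for the Euler--Korteweg model in several space dimensions}, Indiana Univ. Math. J. 56 (2007).
\bibitem{BDS} F.~B\'ethuel, R.~Danchin, and D.~Smets, \emph{On the linear wave regime of the Gross--Pitaevskii equation}, J. Anal. Math. 110 (2010).
\bibitem{BS} J.~Bona and R.~Smith, \emph{The initial-value problem for the Korteweg--de Vries equation}, Philos. Trans. Roy. Soc. London A 278 (1975).
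\bibitem{BSV} T.~Buckmaster, S.~Shkoller, and V.~Vicol, \emph{Formation of point shocks for 3D compressible Euler}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{Ca} R.~Carles, \emph{Semi-classical analysis for nonlinear Schr\"odinger equations}, World Scientific, 2008.
\bibitem{ChG} S.~Chaturvedi and C.~Graham, \emph{The inviscid limit of viscous Burgers at nondegenerate shock formation}, Ann. PDE 9 (2023).
\bibitem{Ch} D.~Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, EMS, 2007.
\bibitem{CG} T.~Claeys and T.~Grava, \emph{Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann--Hilbert approach}, Comm. Math. Phys. 286 (2009).
\bibitem{CV} T.~Claeys and M.~Vanlessen, \emph{The existence of a real pole-free solution of the fourth order analogue of the Painlev\'e I equation}, Nonlinearity 20 (2007).
\bibitem{Du} B.~Dubrovin, \emph{On Hamiltonian perturbations of hyperbolic systems of conservation laws, II: universality of critical behaviour}, Comm. Math. Phys. 267 (2006).
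\bibitem{DGK} B.~Dubrovin, T.~Grava, and C.~Klein, \emph{On critical behaviour in generalized Kadomtsev--Petviashvili equations}, Physica D 333 (2016).
\bibitem{DGKM} B.~Dubrovin, T.~Grava, C.~Klein, and A.~Moro, \emph{On critical behaviour in systems of Hamiltonian partial differential equations}, J. Nonlinear Sci. 25 (2015).
\bibitem{GGM} L.~Gassot, P.~G\'erard, and P.~D.~Miller, \emph{An explicit formula for the solution of the Benjamin--Ono equation and its applications}, arXiv:2610.00770.
\bibitem{Ge} P.~G\'erard, \emph{Remarques sur l'analyse semi-classique de l'\'equation de Schr\"odinger non lin\'eaire}, S\'eminaire EDP, \'Ecole Polytechnique, 1992--1993.
\bibitem{GKE} T.~Grava, C.~Klein, and J.~Eggers, \emph{Shock formation in the dispersionless Kadomtsev--Petviashvili equation}, Nonlinearity 29 (2016).
\bibitem{Gr1} E.~Grenier, \emph{Semiclassical limit of the nonlinear Schr\"odinger equation in small time}, Proc. Amer. Math. Soc. 126 (1998).
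\bibitem{Gr2} E.~Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GP} A.~V.~Gurevich and L.~P.~Pitaevskii, \emph{Nonstationary structure of a collisionless shock wave}, Sov. Phys. JETP 38 (1974).
\bibitem{IN} R.~J.~I\'orio and W.~V.~L.~Nunes, \emph{On equations of KP-type}, Proc. Roy. Soc. Edinburgh A 128 (1998).
\bibitem{JLM} S.~Jin, C.~D.~Levermore, and D.~W.~McLaughlin, \emph{The semiclassical limit of the defocusing NLS hierarchy}, Comm. Pure Appl. Math. 52 (1999).
\bibitem{KWYY} S.~Klainerman, Q.~Wang, S.~Yang, and P.~Yu, \emph{Inevitable shock formation for 3-D compressible Euler flows}, arXiv:2608.09843.
\bibitem{MS} S.~V.~Manakov and P.~M.~Santini, \emph{On the solutions of the dKP equation: the nonlinear Riemann Hilbert problem, longtime behaviour, implicit solutions and wave breaking}, J. Phys. A 41 (2008).
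\bibitem{NSV} I.~Neal, S.~Shkoller, and V.~Vicol, \emph{A characteristics approach to shock formation in 2D Euler with azimuthal symmetry and entropy}, arXiv preprint (2023).
\bibitem{SV} S.~Shkoller and V.~Vicol, \emph{The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions}, Invent. Math. 237 (2024).
\bibitem{Su} B.~I.~Suleimanov, \emph{Solution of the Korteweg--de Vries equation which arises near the breaking point in problems with a slight dispersion}, JETP Lett. 58 (1993).
\end{thebibliography}

\end{document}
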